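# Escaping geodesics in negatively curved manifolds of infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fernández and Melián proved that on a hyperbolic surface of infinite area, the directions of the geodesics that escape to infinity form a set of Hausdorff dimension 1. We prove the corresponding theorem in every dimension, and in variable negative curvature, with no assumption on the topology. We also compute the dimension of the set of slowly escaping geodesics exactly. For hyperbolic manifolds we relate this dimension to the bottom of the essential spectrum.

## 1. Introduction

Throughout, $M=X/\Gamma$ is a complete, connected, non-compact Riemannian manifold of dimension $n\ge2$ with sectional curvature at most $-1$, and $X$ is its universal cover. Fix any $o\in X$, and put $|x|=d(o,x)$ and $\rho(x)=d(x,\Gamma o)$. We also regard $\rho$ as a function on $M$.

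For $\xi\in\partial X$, let $\xi_t$ be the point of the ray $[o,\xi)$ at distance $t$ from $o$. For a function $\psi$ with $\psi(t)\to\infty$, define
$$E=\{\xi:\rho(\xi_t)\to\infty\},\qquad E_{\rm sub}=\{\xi\in E:\liminf_{t\to\infty}\rho(\xi_t)/t=0\},$$
$$E_\psi=\{\xi\in E:\rho(\xi_t)\le\psi(t)\text{ for all large }t\}.$$
Thus $E$ is the set of escaping directions. The points of $E_{\rm sub}$ are non-conical limit points of $\Gamma$.

We write $\dim$ for Hausdorff dimension in the visual metric $e^{-(\xi|\eta)_o}$. We write $\dim_\angle$ for Hausdorff dimension in the round metric of $T^1_oX\cong\partial X$. The two agree in constant curvature $-1$. The round probability measure on $T^1_xX\cong\partial X$ is denoted by $\sigma_x$.

### Previous results

Fernández and Melián [FM] proved a trichotomy for hyperbolic surfaces. If the area is finite, $E$ is countable. If Brownian motion is transient, $E$ has full measure. In the remaining case, $E$ has measure zero and dimension 1. The last assertion is the difficult one, and it has been extended in the following cases.

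* **Surfaces.** Melián, Rodríguez and Tourís [MRT] bounded the visual dimension from below in pinched variable curvature. Mj and Yang [MY] showed that the non-conical limit set has dimension 1 for hyperbolic surfaces of infinite area and Cheeger constant zero.
* **Geometrically infinite hyperbolic 3-manifolds with finitely generated fundamental group.** Bishop–Jones [BJ2], Gönye [G] and Kapovich–Liu [KL] obtained results under bounded geometry. Mj and Yang [MY] then proved in general that the non-conical limit set has dimension 2, using the model manifolds of the ending lamination theorem.
* **Regular coverings.** See Falk–Stratmann [FS] and [MY]. The latter also gives a criterion in terms of geometric limits.

Mj and Yang ask for conditions under which the non-conical limit set has maximal dimension [MY, Question 1.2]. To my knowledge, the general Fernández–Melián theorem was open in every dimension $n\ge3$, even in constant curvature.

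Exact formulas are known for *recurrent* geodesics. They have dimension equal to the critical exponent (Bishop–Jones [BJ1]). Those that also diverge on average have dimension equal to the entropy at infinity (Riquelme–Velozo [RV]). Both sets are disjoint from $E$.

### New results

**Theorem A.** *Suppose that $\operatorname{vol}M=\infty$.*

1. *We have $\dim E\ge n-1$.*
2. *If the curvature tensor $\mathrm{Rm}$ and its derivative $\nabla\mathrm{Rm}$ are bounded, then $\dim_\angle E=n-1$. More precisely, either $\sigma_o(E)>0$, or $\dim_\angle E_\psi=n-1$ for every $\psi\to\infty$.*

Part 1 needs no lower curvature bound. After rescaling, part 2 covers all negatively curved locally symmetric manifolds of infinite volume. It also covers all infinite coverings, regular or not, of closed negatively curved manifolds.

**Corollary.** *For a complete non-compact hyperbolic $n$-manifold, exactly one of the following holds.*

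* *The volume is finite and $E$ is countable.*
* *Brownian motion is transient and $E$ has full measure.*
* *Brownian motion is recurrent, the volume is infinite, and $E$ has measure zero and Hausdorff dimension $n-1$.*

The countability and measure statements are classical [Bow, N]. The dimension statement is Theorem A.

For $S\subset\Gamma$, let $\delta(S)=\inf\{s\ge0:\sum_{\gamma\in S}e^{-s|\gamma o|}<\infty\}$. Write $\rho[x,y]$ for the minimum of $\rho$ on the segment $[x,y]$, and put
$$S_R(x,y)=\{\gamma\in\Gamma:\rho[x,\gamma y]\ge R\}.$$
Call $S$ *elementary* if it lies in a coset $\Gamma_a\gamma_0$, where $\Gamma_a$ is the stabiliser of some $a\in\partial X$. With $\sup\emptyset=0$, define
$$\delta_\infty=\inf_{R>0}\ \sup_{x,y}\delta(S_R(x,y)),\qquad
\delta^*_\infty=\inf_{R>0}\ \sup\{\delta(S_R(x,y)):S_R(x,y)\text{ non-elementary}\}.$$
The number $\delta_\infty$ is the entropy at infinity of [ST, CDST]; see Lemma 7. Let $\delta_{\rm par}=\sup_a\delta(\Gamma_a)$, which is zero if $\Gamma$ has no parabolic elements.

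**Theorem B.** *If $\psi\to\infty$ and $\psi(t)=o(t)$, then*
$$\dim E_\psi=\dim E_{\rm sub}=\delta_\infty^*.$$
*Moreover $\delta^*_\infty\le\delta_\infty\le\max\{\delta^*_\infty,\delta_{\rm par}\}$. So the common dimension equals $\delta_\infty$ if $\Gamma$ has no parabolic elements, or if $\delta_\infty>\delta_{\rm par}$.*

The exception is necessary. A cusped hyperbolic manifold of finite volume has $\delta_\infty=(n-1)/2$, while $E$ is countable.

Let $\lambda_{\rm ess}$ be the bottom of the essential spectrum of $-\Delta$ on $M$. Put $q(s)=s(n-1-s)$ for $s\ge(n-1)/2$, and $q(s)=(n-1)^2/4$ otherwise.

**Theorem C.** *If $M$ is hyperbolic and $\psi$ is as in Theorem B, then*
$$\lambda_{\rm ess}=q(\delta_\infty)=q(\dim E_\psi).$$
*In particular, if $M$ has infinite volume and Cheeger constant zero, then its non-conical limit set has dimension $n-1$.*

This is an Elstrodt–Patterson–Sullivan formula at infinity. A study of the relation between $\delta_\infty$ and the spectrum is announced in [ST, §7.3.3], but I know of no published proof of the first equality.

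The last sentence of Theorem C extends the surface theorem of [MY] to all dimensions. It also recovers their 3-manifold theorem without model manifolds, since those manifolds have Cheeger constant zero (see [MY, §1]).

### Method

The strategy comes from the work of Coates and Gelfert [CG] on interval maps with an infinite invariant measure. Suppose that the orbit segments with a prescribed behaviour have Lebesgue measure that is not exponentially small. Then they generate a repeller of almost full dimension. A sequence of such repellers can be joined by a bridging measure, which stays with each repeller long enough to pay for the next transition. Bridging measures go back to [GR], and related geometric constructions appear in [BJ1, FM, MY].

Here the prescribed behaviour is avoidance of a large compact set. Coates and Gelfert obtain their measure bound from a distributional limit theorem. We obtain ours from Kac's formula, because infinite volume forbids exponential tails for excursions. Two geometric arguments then let us concatenate excursions, and pass between repellers, without returning to the compact set.

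## 2. Preliminaries

Balls $B(x,r)\subset X$ are closed, and $\overline X=X\cup\partial X$. The Gromov product is $(y|z)_x=\frac12(d(x,y)+d(x,z)-d(y,z))$. We use the following standard properties of CAT$(-1)$ spaces [Bou, BH], in which $\kappa\ge1$ is an absolute constant.

**(H1)** The Gromov product extends continuously to $\overline X\times\overline X$, and is infinite exactly on the diagonal of $\partial X$. It is 1-Lipschitz in each variable lying in $X$. It does not decrease when an argument moves outwards along a ray from the base point. Moreover
$$(a|c)_x\ge\min\{(a|b)_x,(b|c)_x\}-\kappa,\qquad (y|a)_x+(x|a)_y=d(x,y).$$
The functions $e^{-(\cdot|\cdot)_x}$ are mutually bi-Lipschitz metrics on $\partial X$.

**(H2)** If $t\le(a|b)_x$, the points at distance $t$ from $x$ on $[x,a]$ and $[x,b]$ are within $\kappa$ of each other. Hence triangles are $\kappa$-slim, and $(y|z)_x\le d(x,[y,z])\le(y|z)_x+\kappa$.

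**(H3)** The segment $[x,y]$ lies within $\max\{d(x,x'),d(y,y')\}$ of $[x',y']$. The ray $[x,\xi)$ lies within $d(x,x')$ of $[x',\xi)$.

**(H4)** We have $\angle_x(a,b)\le\pi e^{-(a|b)_x}$.

To see (H4), take $a,b\in X$ at distances $A,B$ from $x$, and let $g=(a|b)_x$. The comparison angle $\theta$ satisfies
$$\sin^2(\theta/2)=\frac{\sinh(A-g)\sinh(B-g)}{\sinh A\,\sinh B}\le e^{-2g}.$$
The case of boundary points follows by continuity.

By (H3), the set $E$ is $\Gamma$-invariant and independent of $o$. By slimness,
$$\rho[x,z]\ge\min\{\rho[x,y],\rho[y,z]\}-\kappa.\tag{1}$$

Call $x\in X$ *minimal* if $|x|=\rho(x)$. Every $\Gamma$-orbit contains a minimal point. If $x$ is minimal, so is every point of $[o,x]$.

Let $\mathcal B(\xi,t)=\{\eta\in\partial X:(\xi|\eta)_o\ge t\}$ be the visual ball of radius $e^{-t}$. Let $\mathrm{Sh}_x(y,r)$ be the set of $\eta\in\partial X$ such that $[x,\eta)$ meets $B(y,r)$.

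**Lemma 1.** *Let $\kappa\le\Delta_1\le\Delta_2\le\cdots$, and let $z_0=o,z_1,z_2,\dots$ be points of $X$ with*
$$(z_{j-1}|z_{j+1})_{z_j}\le\Delta_j,\qquad d(z_{j-1},z_j)\ge20\Delta_j\qquad(j\ge1).$$
*Then $z_j$ converges to some $\xi\in\partial X$. With $t_j=(z_j|\xi)_o$, the following hold for $j\ge1$.*

* *(a) $(o|z_m)_{z_j}\le3\Delta_j$ for all $m>j$, and $|z_j|-3\Delta_j\le t_j\le|z_j|$.*
* *(b) $|z_j|\ge|z_{j-1}|+d(z_{j-1},z_j)-6\Delta_j$, and $t_j\ge t_{j-1}+11\kappa$.*
* *(c) If $t_{j-1}\le t\le t_j$, then $\xi_t$ is within $3\kappa$ of $[z_{j-1},z_j]$.*

*Proof.* Put $\Delta_0=\kappa$. We show by induction that $(o|z_{j+1})_{z_j}\le\Delta_j+\kappa$. This is trivial for $j=0$. If it holds for $j-1$, then
$$(o|z_{j-1})_{z_j}=d(z_{j-1},z_j)-(o|z_j)_{z_{j-1}}\ge18\Delta_j.$$
So (H1) gives $\Delta_j\ge\min\{18\Delta_j,(o|z_{j+1})_{z_j}\}-\kappa$, which completes the induction.

The same induction, run backwards from $z_m$, gives $(z_m|z_{j+1})_{z_j}\ge18\Delta_{j+1}$ for $j<m$. One more application of (H1) gives $(o|z_m)_{z_j}\le\Delta_j+2\kappa\le3\Delta_j$. This implies the first inequality of (b), and also
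$$(z_j|z_m)_o\ge|z_j|-3\Delta_j\ge|z_{j-1}|+11\Delta_j.$$
Convergence and the rest of (a) and (b) follow.

For (c), let $g=(z_{j-1}|z_j)_o$. Since $t_{j-1}\ge\min\{g,t_j\}-\kappa$, part (b) gives $g\le t_{j-1}+\kappa$. By (H2), $\xi_t$ is within $\kappa$ of the point of $[o,z_j]$ at distance $t$ from $o$. That point is within $\kappa$ of the point at distance $\max\{t,g\}$ from $o$. The latter is within $\kappa$ of $[z_{j-1},z_j]$, by (H2) applied at $z_j$. ∎

## 3. The bridging construction

A *weight* is a symmetric $\Gamma$-invariant function $w:X\times X\to(0,\infty)$ for which there is a nondecreasing function $C(D)\ge1$ such that:

* **(W1)** $C(D)^{-1}\le w(x,y)\le C(D)$ if $d(x,y)\le D$;
* **(W2)** $C(D)^{-1}\le\dfrac{w(x,z)}{w(x,y)w(y,z)}\le C(D)$ if $(x|z)_y\le D$.

After enlarging $C$, these imply:

* **(W3)** $w(x,y')\le C(D)\,w(x,y)$ if $d(y,y')\le D$.

The function $e^{-sd(x,y)}$ is a weight for every real $s$, and products of weights are weights.

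A *gate of depth $R$* for $w$ is a triple $(x,a^+,a^-)$, with $x\in X$ and $a^+\ne a^-$ in $\partial X$, such that
$$\sum\{w(x,\gamma x):\gamma\in S_R(x,x),\ \gamma x\in V^+,\ \gamma^{-1}x\in V^-\}=\infty\tag{2}$$
for all neighbourhoods $V^\pm$ of $a^\pm$ in $\overline X$. Necessarily $\rho(x)\ge R$. Translating a gate by an element of $\Gamma$ gives a gate of the same depth. So does exchanging $a^+$ and $a^-$, as one sees by replacing $\gamma$ with $\gamma^{-1}$.

**Lemma 2.** *If $S=S_R(x,y)$ is non-elementary and $\sum_{\gamma\in S}w(x,\gamma y)=\infty$, then $w$ has a gate of depth $R-2\kappa$.*

*Proof.* Fix $\gamma_0\in S$ and put $A=S\gamma_0^{-1}$. For $\gamma\in S$, the segment $[\gamma y,\gamma\gamma_0^{-1}x]$ is a translate of $[\gamma_0y,x]$. Hence $A\subset S_{R-\kappa}(x,x)$ by (1), and $\sum_{\gamma\in A}w(x,\gamma x)=\infty$ by (W3).

By compactness of $\overline X\times\overline X$, there is a pair $(a^+,a^-)$ such that this series still diverges when $(\gamma x,\gamma^{-1}x)$ is restricted to any neighbourhood of the pair. By discreteness, $a^\pm\in\partial X$. If $a^+\ne a^-$, we are done.

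Suppose that $a^+=a^-=a$. Since $S$ is non-elementary, some $h\in A$ satisfies $ha\ne a$. By (1), $hA\subset S_{R-2\kappa}(x,x)$. By (W3), $w(x,h\gamma x)=w(h^{-1}x,\gamma x)$ is comparable to $w(x,\gamma x)$.

As $(\gamma x,\gamma^{-1}x)\to(a,a)$, we have $h\gamma x\to ha$. We also have $(h\gamma)^{-1}x\to a$, because this point is at the fixed distance $d(x,hx)$ from $\gamma^{-1}x$. So $(x,ha,a)$ is a gate of depth $R-2\kappa$. ∎

**Proposition 3.** *Suppose that $w$ has gates of arbitrarily large depth. Let $\varepsilon>0$ and $\psi\to\infty$. Then there are a compact set $Z\subset E_\psi$, a probability measure $\nu$ on $Z$, and a constant $C_0$ such that*
$$\nu(\mathcal B(\xi,t))\le C_0\,e^{\varepsilon t}\,w(o,\xi_t)\qquad(\xi\in Z,\ t\ge0).$$

*Proof.* Let $w'=we^{\varepsilon d/2}$, and let $C(\cdot)$ be as in (W1)–(W3) for $w'$.

**Step 1: bridges that stay far out.** Take gates $(x_i,a_i^+,a_i^-)$, $i\ge1$, of depths $R_i\to\infty$. After translating them, assume that every $x_i$ is minimal. After passing to a subsequence, assume that $x_i$ converges to a point of $\partial X$. Put $x_0=o$.

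Each $p\in[x_{i-1},x_i]$ is within $\kappa$ of a point of $[o,x_{i-1}]\cup[o,x_i]$, and that point is minimal. So $\rho(p)\ge|p|-2\kappa$, and therefore
$$\rho[x_{i-1},x_i]\ge(x_{i-1}|x_i)_o-2\kappa\longrightarrow\infty.\tag{3}$$

Exchanging $a_{i+1}^+$ and $a_{i+1}^-$ if necessary, arrange inductively that $a_{i+1}^+\ne a_i^-$. Choose closed neighbourhoods $V_i^\pm$ of $a_i^\pm$ such that $V_i^-$ is disjoint from $V_i^+\cup V_{i+1}^+$. By compactness, there are $\kappa\le D_1\le D_2\le\cdots$ with
$$(u|v)_{x_i}+d(x_{i-1},x_i)\le D_i\qquad(u\in V_i^-,\ v\in V_i^+\cup V_{i+1}^+).\tag{4}$$

**Step 2: finite alphabets.** Consider the divergent series (2) for the $i$-th gate and the neighbourhoods $V_i^\pm$. For infinitely many integers $T$, its terms with $T\le d(x_i,\gamma x_i)<T+1$ have sum at least $T^{-2}$. The corresponding $w'$-sum is at least $e^{\varepsilon T/2}T^{-2}$.

Let $N_i=\#\{\gamma:d(x_i,\gamma x_i)\le20D_i\}$. By greedy colouring, $\Gamma$ splits into $N_i$ classes, in each of which the points $\gamma x_i$ are more than $20D_i$ apart. Since $N_i$ is independent of $T$, we can choose $T_i\ge25D_i$ and a finite set $\mathcal A_i\subset S_{R_i}(x_i,x_i)$ such that:

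* $\gamma x_i\in V_i^+$, $\gamma^{-1}x_i\in V_i^-$ and $T_i\le d(x_i,\gamma x_i)<T_i+1$ for all $\gamma\in\mathcal A_i$;
* $d(\gamma x_i,\gamma'x_i)>20D_i$ for distinct $\gamma,\gamma'\in\mathcal A_i$;
* $\sum_{\gamma\in\mathcal A_i}w'(x_i,\gamma x_i)\ge C(3D_i)^2$.

Normalising the last sum gives a probability vector $p_i$ on $\mathcal A_i$ with
$$p_i(\gamma)\le C(3D_i)^{-2}\,w'(x_i,\gamma x_i).\tag{5}$$

**Step 3: the measure.** Choose positive integers $k_i$ so large that
$$C(2T_{i+1})\le e^{\varepsilon k_i/2},\qquad \inf_{t\ge k_i}\psi(t)\ge|x_i|+|x_{i+1}|+2T_{i+1}.\tag{6}$$
Put $i(0)=0$. Put $i(j)=1$ for the first $k_1$ positive integers $j$, then $i(j)=2$ for the next $k_2$, and so on. Give $\Omega=\prod_{j\ge1}\mathcal A_{i(j)}$ the product of the measures $p_{i(j)}$. For $\omega=(\gamma_j)\in\Omega$, set
$$z_0=o,\qquad z_j=\gamma_1\cdots\gamma_j\,x_{i(j)}.$$

Let $i=i(j)$. The segment $[z_{j-1},z_j]$ is a translate of $[x_{i(j-1)},\gamma_jx_i]$, where $x_{i(j-1)}\in\{x_{i-1},x_i\}$. Hence
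$$T_i-D_i\le d(z_{j-1},z_j)\le T_i+2D_i.\tag{7}$$
By (4),
$$(z_{j-1}|z_{j+1})_{z_j}=\big(\gamma_j^{-1}x_{i(j-1)}\,\big|\,\gamma_{j+1}x_{i(j+1)}\big)_{x_i}\le D_i.$$
So Lemma 1 applies with $\Delta_j=D_{i(j)}$. It gives a limit point $\xi=\xi(\omega)$ and times $t_j\ge j$.

If two sequences agree in the first $j$ places, their limit points have Gromov product at least $j-\kappa$. Thus $\omega\mapsto\xi(\omega)$ is continuous. Let $Z$ be its image, and let $\nu$ be the image of the product measure.

**Step 4: slow escape.** Let $t_{j-1}\le t\le t_j$ with $i=i(j)\ge2$. Lemma 1(c) and (7) give
$$t\ge k_{i-1},\qquad d(\xi_t,z_{j-1})\le2T_i.\tag{8}$$
So $\rho(\xi_t)\le|x_{i-1}|+|x_i|+2T_i\le\psi(t)$ by (6). On the other hand, Lemma 1(c) and (1) give
$$\rho(\xi_t)\ge\min\{R_i,\rho[x_{i-1},x_i]\}-4\kappa,$$
which tends to infinity by (3). Hence $Z\subset E_\psi$.

**Step 5: separation.** Suppose that $\omega$ and $\omega'$ first differ in place $\ell$. Use primes for the objects associated with $\omega'$, and write $D=D_{i(\ell)}$ and $\mu=\min\{|z_\ell|,|z'_\ell|\}$.

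By (7) and Lemma 1(b), $|z_\ell|$ and $|z'_\ell|$ differ by at most $9D$. Since $d(z_\ell,z'_\ell)>20D$, we get $(z_\ell|z'_\ell)_o<\mu-5D$. By Lemma 1(a) and (H1),
$$(z_\ell|z'_\ell)_o\ge\min\{\mu-3D,(\xi|\xi')_o\}-2\kappa.$$
These two inequalities force
$$(\xi|\xi')_o<\mu-3D\le t_\ell.\tag{9}$$

**Step 6: the estimate.** By Lemma 1(a), (W2), (W3) and (5), for every $\ell\ge1$ we have
$$w'(o,z_\ell)\ge w'(o,z_{\ell-1})\,p_{i(\ell)}(\gamma_\ell).$$
Let $t,j,i$ be as in Step 4. By (9), every $\omega'$ with $\xi'\in\mathcal B(\xi,t)$ agrees with $\omega$ in the first $j-1$ places. Using (8) and (6), we obtain
$$\nu(\mathcal B(\xi,t))\le\prod_{\ell<j}p_{i(\ell)}(\gamma_\ell)\le\frac{w'(o,z_{j-1})}{w'(o,o)}\le C(0)\,C(2T_i)\,w'(o,\xi_t)\le C(0)\,e^{\varepsilon t}w(o,\xi_t).$$
The remaining values of $t$ are at most $2k_1T_1$. They are handled by (W1), after enlarging the constant. ∎

## 4. Proof of Theorem A

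### Infinite volume produces gates

**Lemma 4.** *Let $w_0$ be a weight with $\sigma_x(\mathrm{Sh}_x(y,1))\le Cw_0(x,y)$ for all $x,y$. Suppose that $\operatorname{vol}M=\infty$ and that $\sigma_x(E)=0$ for every $x$. Then, for $0<\varepsilon<1/2$, the weight $w=w_0e^{\varepsilon d}$ has gates of arbitrarily large depth.*

*Proof.* Suppose not. By Lemma 2, there is $R>0$ such that for all $x,y$, either $\sum_{\gamma\in S_R(x,y)}w(x,\gamma y)<\infty$ or $S_R(x,y)$ is elementary.

Let $m=\int\sigma_x\,d\mathrm{vol}(x)$ be the Liouville measure. It is invariant under the geodesic flow $g^t$ and under $v\mapsto-v$. Let $c_v$ be the geodesic with initial vector $v$. For a compact set $L\subset M$ and an integer $k\ge1$, put
$$F_k(L)=\{v\in T^1M:\ c_v(0),c_v(k)\in L,\ \ \rho\circ c_v\ge R+1\text{ on }[0,k]\}.$$
We claim that
$$m(F_k(L))\le C_Le^{-\varepsilon k}.\tag{10}$$

Cover $L$ by the projections of finitely many unit balls in $X$. A vector of $F_k(L)$ lifts to a vector $v$ with $p=c_v(0)\in B(x,1)$ and $p'=c_v(k)\in B(\gamma y,1)$, where $x,y$ are centres of these balls. By (H3), $\gamma\in S_R(x,y)$. It suffices to treat one pair $x,y$.

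*Case 1: the series converges.* Only elements $\gamma$ with $d(x,\gamma y)\ge k-2$ occur. By the shadow bound and (W3), each contributes measure at most $C_xw_0(x,\gamma y)$. The total is at most
$$C_x\,e^{-\varepsilon(k-2)}\sum_{\gamma\in S_R(x,y)}w(x,\gamma y).$$

*Case 2: $S_R(x,y)\subset\Gamma_a\gamma_0$.* Then $\gamma^{-1}a=\gamma_0^{-1}a=:b$ for all $\gamma\in S_R(x,y)$. Since $(p'|a)_p+(p|a)_{p'}=k$, one of these two products is at least $k/2$. By (H4), one of the following holds:

* the vector $v$, based in $B(x,1)$, is within angle $\pi e^{-k/2}$ of the direction to $a$;
* the vector $-\gamma^{-1}g^kv$, based in $B(y,1)$, is within angle $\pi e^{-k/2}$ of the direction to $b$.

By the invariance of $m$, each condition confines the projection of $v$ to a subset of $T^1M$ of measure $O(e^{-(n-1)k/2})$. This subset does not depend on $\gamma$. This proves (10).

Apply the Borel–Cantelli lemma to (10), with $L$ running through an exhaustion of $M$. It shows that almost every $v$ with $\rho\circ c_v\ge R+1$ on $[0,\infty)$ is escaping. By hypothesis, the escaping vectors form a null set. So almost every geodesic visits $K=\{\rho\le R+2\}\subset M$ at some integer time $\ge0$. By symmetry, it also does so at some integer time $\le0$.

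If two consecutive integer-time visits to $K$ are at least 2 apart, then $\rho\ge R+1$ throughout the interval between them. Hence almost every vector not based in $K$ belongs to $g^jF_k(K)$ for some $0<j<k$. Therefore
$$\operatorname{vol}M\le\operatorname{vol}K+\sum_kk\,m(F_k(K))<\infty,$$
a contradiction. ∎

**Proof of Theorem A(1).** If $\sigma_x(E)>0$ for some $x$, then $E$ has dimension $n-1$ in the angle metric at $x$. So $\dim E\ge n-1$ by (H4) and (H1).

Otherwise, take $w_0=e^{-(n-1)d}$. Every $\eta\in\mathrm{Sh}_x(y,1)$ satisfies $(y|\eta)_x\ge d(x,y)-1$, so (H4) gives the shadow bound required in Lemma 4. Lemma 4 and Proposition 3 then give a measure on $E_\psi$ with
$$\nu(\mathcal B(\xi,t))\le C_0e^{-(n-1-2\varepsilon)t}.$$
By the mass distribution principle, $\dim E_\psi\ge n-1-2\varepsilon$. Let $\varepsilon\to0$. ∎

### The Jacobian weight

For the rest of this section, assume that $\mathrm{Rm}$ and $\nabla\mathrm{Rm}$ are bounded. Let $-b^2$ be a lower bound for the curvature.

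Let $c$ be the geodesic from $x$ to $y$, of length $T$. Let $\mathcal K(t)$ be the matrix of $\mathrm{Rm}(\cdot,c')c'$ in a parallel orthonormal frame of $c'^\perp$. Solve
$$A''+\mathcal KA=0,\qquad A(0)=0,\quad A'(0)=I,$$
and put $J(x,y)=\det A(T)$. This is the volume density in polar coordinates at $x$.

The matrix $U=A'A^{-1}$ is symmetric and satisfies $U'+U^2+\mathcal K=0$. By Riccati comparison, $\coth t\le U(t)\le b\coth(bt)$. In particular, $J(x,y)\ge1$ when $d(x,y)\ge1$.

**Lemma 5.** *The function $w_J=1/\max\{1,J\}$ is a weight.*

*Proof.* Invariance is clear, and (W1) follows from the comparison bounds. For symmetry, let $\hat A$ solve the same equation with $\hat A(T)=0$ and $\hat A'(T)=-I$. The Wronskian $A^{\top}\hat A'-A'^{\top}\hat A$ is constant. So $\hat A(0)=A(T)^{\top}$, and $J(y,x)=J(x,y)$.

Next we show that
$$|\nabla_y\log J(x,y)|\le C\qquad\text{if }T=d(x,y)\ge1.\tag{11}$$
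The radial derivative is $\operatorname{tr}U(T)$, which is bounded.

For a tangential derivative, rotate the initial direction of $c$ with a parameter $s$, so that the variation field $Y$ has $|Y(T)|=1$. Then $|Y(t)|\le\sinh t/\sinh T$ and $|Y'(0)|\le1/\sinh T$. Apply the same rotation to the initial frame $e_1,\dots,e_n=c'$, and extend it by parallel transport in $t$. Then $|\nabla_se_k(0)|\le|Y'(0)|$ and $\nabla_t\nabla_se_k=\mathrm{Rm}(c',Y)e_k$. It follows that $|\nabla_se_k(t)|\le Ce^{t-T}$. The bounds on $\mathrm{Rm}$ and $\nabla\mathrm{Rm}$ now give
$$\|\partial_s\mathcal K(t)\|\le Ce^{t-T}.$$

The matrix $A^{\top}(\partial_sU)A=A^{\top}\partial_sA'-A'^{\top}\partial_sA$ vanishes at $t=0$, and its $t$-derivative is $-A^{\top}(\partial_s\mathcal K)A$. Also $\|A(u)A(t)^{-1}\|\le1$ for $u\le t$, because $U\ge0$. Hence
$$\|\partial_sU(t)\|\le\int_0^t\|\partial_s\mathcal K(u)\|\,du\le Ce^{t-T}.$$
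So $\partial_s\log J=\int_0^T\operatorname{tr}\partial_sU\,dt$ is bounded. This proves (11).

Together, (11) and (W1) give (W3) for $w_J$. By (H2), it therefore suffices to prove (W2) when $y\in[x,z]$ and $d(x,y),d(y,z)\ge1$.

Let $y_t$ be the point at distance $t$ beyond $y$ on this geodesic. Let $U_1,U_2$ be the Riccati solutions at $y_t$ associated with the centres $x$ and $y$. For $t\ge1$ both are bounded and at least $I$, and
$$(U_2-U_1)'=-U_2(U_2-U_1)-(U_2-U_1)U_1.$$
Thus $\|U_2-U_1\|\le Ce^{-2t}$. Integrating the trace shows that $\log J(x,y_t)-\log J(y,y_t)$ changes by $O(1)$ on $[1,\infty)$. At $t=1$ it equals $\log J(x,y)+O(1)$. This proves (W2). ∎

**Lemma 6.** *For $r\ge1$ we have $\sigma_x(\mathrm{Sh}_x(y,r))\le C_rw_J(x,y)$. For $t\ge2$ we have $\sigma_o(\mathcal B(\xi,t))\ge c\,w_J(o,\xi_t)$, with $c>0$. Each $\sigma_x$ is absolutely continuous with respect to $\sigma_o$.*

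*Proof.* Balls of a fixed radius in $X$ have volume bounded above and below. Suppose that $d(x,y)\ge r+2$. Then $J(x,\cdot)$ is comparable to $1/w_J(x,y)$ on $B(y,r+1)$.

A ray from $x$ that meets $B(y,r)$ spends time at least 1 in $B(y,r+1)$. Integration in polar coordinates gives the first bound. For $d(x,y)<r+2$, that bound follows from (W1).

A ray spends time at most 2 in $B(y,1)$. So the same integration gives $\sigma_x(\mathrm{Sh}_x(y,1))\ge c\,w_J(x,y)$ when $d(x,y)\ge3$. By (H1)–(H3),
$$\mathrm{Sh}_o(\xi_{t+1},1)\subset\mathcal B(\xi,t)\subset\mathrm{Sh}_x(\xi_t,\kappa+|x|).$$
With (W3), this gives the second bound. It also gives
$$\sigma_x(\mathcal B(\xi,t))\le C_x\,\sigma_o(\mathcal B(\xi,t+2))\qquad(t\ge2).$$
Since $e^2>5$, the $5r$-covering lemma yields $\sigma_x(O)\le C_x\sigma_o(O)$ for every open $O\subset\partial X$. Absolute continuity follows. ∎

**Proof of Theorem A(2).** If $\sigma_o(E)>0$, there is nothing to prove. Otherwise $\sigma_x(E)=0$ for all $x$, by Lemma 6. Apply Lemma 4 with $w_0=w_J$, and then Proposition 3. Using Lemma 6 again, we obtain a probability measure $\nu$ on a compact set $Z\subset E_\psi$ with
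$$\nu(\mathcal B(\xi,t))\le Ce^{2\varepsilon t}\,\sigma_o(\mathcal B(\xi,t+1))\qquad(\xi\in Z,\ t\ge2).$$

Let $O$ be a ball of small radius $r=e^{-t}$ in the angle metric. Choose a maximal set $\{\xi^l\}\subset O\cap Z$ whose pairwise visual distances exceed $e^{-t}$. The balls $\mathcal B(\xi^l,t)$ cover $O\cap Z$. The balls $\mathcal B(\xi^l,t+1)$ are disjoint, and by (H4) they lie in one angular ball of radius $(1+\pi)r$. Hence
$$\nu(O)\le Ce^{2\varepsilon t}\sum_l\sigma_o(\mathcal B(\xi^l,t+1))\le C'r^{\,n-1-2\varepsilon}.$$
So $\dim_\angle E_\psi\ge n-1-2\varepsilon$. Let $\varepsilon\to0$. ∎

## 5. Proof of Theorem B

An elementary set $S$ has $\delta(S)\le\delta_{\rm par}$. This gives $\delta^*_\infty\le\delta_\infty\le\max\{\delta_\infty^*,\delta_{\rm par}\}$. Since $E_\psi\subset E_{\rm sub}$, two inequalities remain.

**The bound $\dim E_\psi\ge\delta^*_\infty$.** Let $0<s<\delta^*_\infty$. By Lemma 2, the weight $e^{-sd}$ has gates of arbitrarily large depth. Proposition 3 and the mass distribution principle give $\dim E_\psi\ge s-\varepsilon$ for every $\varepsilon>0$.

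**The bound $\dim E_{\rm sub}\le\delta^*_\infty$.** Let $s>\delta^*_\infty$. Choose $R$ such that $\delta(S_R(x,y))<s$ whenever $S_R(x,y)$ is non-elementary. Let $\Lambda(x,y)$ be the set of $\xi\in\partial X$ for which there are $\gamma_k\in S_R(x,y)$ with
$$|\gamma_ky|\to\infty,\qquad(\gamma_ky|\xi)_o/|\gamma_ky|\to1.$$

If $S_R(x,y)$ is elementary, then $\Lambda(x,y)$ lies in the limit set of some $\Gamma_a$. A discrete group that fixes a boundary point has at most two limit points [T], so $\Lambda(x,y)$ is finite.

Otherwise, fix $0<\theta<1$. Each point of $\Lambda(x,y)$ lies in infinitely many of the sets $\{\xi:(\gamma y|\xi)_o\ge\theta|\gamma y|\}$ with $\gamma\in S_R(x,y)$. These sets have diameter at most $e^{\kappa-\theta|\gamma y|}$, so $\dim\Lambda(x,y)\le s/\theta$. In both cases, therefore, $\dim\Lambda(x,y)\le s$.

It remains to cover $E_{\rm sub}$ by the sets $\Lambda(x,y)$ with $x,y$ in a countable dense set $Q\subset X$. Let $\xi\in E_{\rm sub}$, and put $R'=R+\kappa+1$. Choose $t_0$ such that $\rho(\xi_t)\ge R'$ for $t\ge t_0$. Choose $t_k\ge t_0$ with $t_k\to\infty$ and $\rho(\xi_{t_k})=o(t_k)$.

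Write $\xi_{t_k}=\gamma_ky_k$ with $y_k$ minimal. Let $y'_k$ be the point of $[o,y_k]$ with $|y'_k|=R'$. Then $\rho[y_k,y_k']\ge R'$, so (1) gives
$$\rho[\xi_{t_0},\gamma_ky'_k]\ge R+1.$$
After passing to a subsequence, there are $x,y\in Q$ with $d(x,\xi_{t_0})\le1$ and $d(y,y'_k)\le1$ for all $k$. By (H3), $\gamma_k\in S_R(x,y)$. Finally $d(\gamma_ky,\xi_{t_k})=o(t_k)$, so $\xi\in\Lambda(x,y)$. ∎

We now check that $\delta_\infty$ is the usual entropy at infinity. For a non-empty compact set $K\subset X$, let $\Gamma_K$ be the set of $\gamma$ such that $[x,\gamma y]\cap\Gamma K\subset K\cup\gamma K$ for some $x,y\in K$. The entropy at infinity is defined in [CDST, §3.1] as $\inf_K\delta(\Gamma_K)$.

**Lemma 7.** *We have $\delta_\infty=\inf_K\delta(\Gamma_K)$.*

*Proof.* Let $K=B(o,R+1)$. For all but finitely many $\gamma\in\Gamma_K$, the balls $K$ and $\gamma K$ are disjoint, and they are joined by a segment on which $\rho\ge R+1$. Then $\gamma\in S_R(x,y)$ for some $x,y$ in a fixed finite 1-dense subset of $K$. This gives $\inf_K\delta(\Gamma_K)\le\delta_\infty$.

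Conversely, let $p\in K\subset B(o,r)$ and $R>2r+2\kappa$. To bound $\delta(S_R(x,y))$ we may assume that $x$ and $y$ are minimal, because $S_R(gx,hy)=gS_R(x,y)h^{-1}$.

For $\gamma\in S_R(x,y)$, the segment $[p,\gamma p]$ lies within $r+2\kappa$ of $[o,x]\cup[x,\gamma y]\cup\gamma[y,o]$. So it meets $\Gamma K$ only within distance $3r+2\kappa$ of $o$ or of $\gamma o$. For large $|\gamma o|$, consider the last such point near $o$ and the first such point near $\gamma o$. They lie in $\alpha K$ and $\gamma\beta K$, with $\alpha,\beta$ in a fixed finite set, and $\alpha^{-1}\gamma\beta\in\Gamma_K$. Hence $\delta(S_R(x,y))\le\delta(\Gamma_K)$. ∎

## 6. Proof of Theorem C

Now $X=\mathbb H^n$. For an open set $O\subset M$, let $\lambda_0(O)$ be the infimum of $\int|\nabla f|^2/\int f^2$ over non-zero $f\in C_c^\infty(O)$. We use three classical facts.

* We have $\lambda_{\rm ess}=\sup_K\lambda_0(M\setminus K)$, with $K$ ranging over compact sets [DL].
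* We have $\lambda_{\rm ess}\le(n-1)^2/4$. This follows from the first fact and Cheng's comparison theorem [C], which bounds $\lambda_0$ of a ball in $M$ by that of a ball of the same radius in $\mathbb H^n$.
* A connected non-compact manifold $O$ without boundary carries a positive solution of $\Delta u=-\lambda u$ for each $\lambda\le\lambda_0(O)$ [S, Theorem 2.1].

Let $s_*\ge(n-1)/2$ satisfy $s_*(n-1-s_*)=\lambda_{\rm ess}$. We show that $s_*=\max\{\delta_\infty,(n-1)/2\}$.

### Step 1: $\delta_\infty\le s_*$

Let $s>s_*$ and $\lambda=s(n-1-s)<\lambda_{\rm ess}$. By the facts above, there are $R_0>0$ and a positive $\Gamma$-invariant function $u$ on $\{\rho>R_0\}\subset X$ with $\Delta u=-\lambda u$. Extend $u$ by zero.

Suppose that $B(z,r)\subset\{\rho>R_0\}$. Radial eigenfunctions are determined by their value at the centre. So the mean of $u$ over $\partial B(z,r)$ equals
$$u(z)\int_{S^{n-1}}(\cosh r-\sinh r\cos\theta)^{-s}\,d\sigma,$$
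where $\theta$ is the polar angle. For $r\ge1$, the expression in parentheses is at least $c(e^{-r}+e^r\theta^2)$. Since $2s>n-1$, the integral is $O(e^{(s-n+1)r})$.

For $T\ge3$, define the positive operator
$$Pf(z)=\mathbf 1_{\{\rho>R_0+T\}}(z)\int_{B(z,T)}f.$$
The estimate above gives $Pu\le C_1e^{sT}u$, with $C_1$ independent of $T$.

Put $R=R_0+T+2$, and let $v_1$ be the volume of a unit ball. Suppose that $\gamma\in S_R(x,y)$ and $d(x,\gamma y)\le k(T-2)$. Divide $[x,\gamma y]$ into $k$ equal parts at points $p_0,\dots,p_k$. Then $P\mathbf 1_{B(p_l,1)}\ge v_1\mathbf 1_{B(p_{l-1},1)}$ for each $l$, so
$$P^k\mathbf 1_{B(\gamma y,1)}(x)\ge v_1^k.$$
Also $\sum_{\gamma\in\Gamma}\mathbf 1_{B(\gamma y,1)}\le C_yu$, because $u$ is positive on $B(y,1)$ and the action is proper. Hence the number of such $\gamma$ is at most $C_yu(x)(C_1e^{sT}/v_1)^k$.

For large $T$ this gives
$$\delta_\infty\le\frac{sT+\log(C_1/v_1)}{T-2}.$$
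Let $T\to\infty$, and then let $s\downarrow s_*$.

### Step 2: $s_*\le\max\{\delta_\infty,(n-1)/2\}$

Let $s>\max\{\delta_\infty,(n-1)/2\}$. Choose $R$ such that $\delta(S_R(x,y))<s$ for all $x,y$. Let $F$ be a finite 1-dense subset of $B(o,R+2)$, and put
$$H=\{h\in\Gamma:|ho|\le2R+5\}\cup\bigcup_{x,y\in F}S_R(x,y).$$
Choose $\tau>0$ such that
$$e^{-\tau+s(2R+4)}\sum_{h\in H}e^{-s|ho|}<1.\tag{12}$$
Let $V\ge0$ be the lift to $X$ of a smooth compactly supported function on $M$, with $V\ge\tau$ on $\{\rho\le R+3\}$. Define
$$u_\gamma(z)=\exp\Big(-s\,d(\gamma o,z)-\int_{[\gamma o,z]}V\Big),\qquad u=\sum_{\gamma\in\Gamma}u_\gamma .$$

*Convergence at $o$.* Let $\gamma\ne1$, and let $c:[0,\ell]\to X$ parametrise $[o,\gamma o]$. Let $0=t_0<\dots<t_{k-1}$ be the integers in $[0,\ell)$ at which $\rho\circ c\le R+2$, and put $t_k=\ell$. Then $\int_cV\ge\tau(k-1)$.

Choose $g_j\in\Gamma$ with $d(c(t_j),g_jo)\le R+2$, taking $g_0=1$ and $g_k=\gamma$. Put $h_j=g_{j-1}^{-1}g_j$, so that $\gamma=h_1\cdots h_k$ and
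$$|h_jo|\le t_j-t_{j-1}+2R+4.$$
Either $t_j-t_{j-1}\le1$, or $\rho\circ c\ge R+1$ on $[t_{j-1},t_j]$. In both cases $h_j\in H$. Moreover
$$u_\gamma(o)\le e^{\tau}\prod_{j=1}^k\big(e^{-\tau+s(2R+4)}e^{-s|h_jo|}\big).$$
Summing over all words in $H$ and using (12), we get $u(o)<\infty$.

*Derivatives.* Use polar coordinates $(r,\theta)$ centred at $\gamma o$. Then $u_\gamma=e^{-sr-\varphi}$, where $\varphi(r,\theta)=\int_0^rV(t,\theta)\,dt$.

As $\theta$ moves along a great circle at unit speed, the point $(t,\theta)$ has speed $\sinh t$ and acceleration of size $\sinh t\cosh t$. So the first and second $\theta$-derivatives of $V$ are bounded by $C\sinh t$ and $C\sinh t\cosh t$ respectively.

Let $z=(r,\theta)\ne\gamma o$, and let $L=d(z,\operatorname{supp}V)\le r$. Then $V$ vanishes near $(t,\theta)$ for $r-L<t\le r$. Integrating over $[0,r-L]$ gives
$$\frac{|\nabla_\theta\varphi|}{\sinh r}\le Ce^{-L},\qquad\frac{|\Delta_\theta\varphi|}{\sinh^2r}\le Ce^{-2L},$$
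with $C$ independent of $\gamma$ and $z$.

Since $\partial_r\varphi=V$, the gradients of $\log u_\gamma$ are uniformly bounded. Hence $u$ converges locally uniformly. It is positive, $\Gamma$-invariant, and $C^1$ away from $\Gamma o$.

Where $L>0$ we have $\partial_r\varphi=0$, and so
$$\frac{\Delta u_\gamma}{u_\gamma}=s^2-s(n-1)\coth r+|\nabla\varphi|^2-\Delta\varphi\le-s(n-1-s)+Ce^{-2L}.$$

*Conclusion.* Fix $L_0>0$. Let $O\subset M$ be the set of points at distance more than $L_0$ from $\operatorname{supp}V$, and put $\lambda=s(n-1-s)-Ce^{-2L_0}$. Summing over $\gamma$ shows that $\Delta u\le-\lambda u$ weakly on $O$. For $f\in C_c^\infty(O)$, it follows that
$$\int|\nabla f|^2\ge\int\langle\nabla u,\nabla(f^2/u)\rangle\ge\lambda\int f^2 .$$
The complement of $O$ is compact, so $\lambda_{\rm ess}\ge\lambda$. Letting $L_0\to\infty$ gives $\lambda_{\rm ess}\ge s(n-1-s)$, that is, $s_*\le s$.

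Steps 1 and 2 prove that $\lambda_{\rm ess}=q(\delta_\infty)$.

### Step 3: the dimension

We check that $\delta_{\rm par}\le(n-1)/2$. For $\gamma\in\Gamma_a$, (H1) gives
$$(\gamma o|a)_o+(\gamma^{-1}o|a)_o=|\gamma o|.$$
So at least half of the $\gamma\in\Gamma_a$ with $T\le|\gamma o|<T+1$ satisfy $(\gamma o|a)_o\ge T/2$. By (H4), the corresponding balls $B(\gamma o,1)$ lie in the intersection of $B(o,T+2)$ with a cone of angle $O(e^{-T/2})$. This region has volume $O(e^{(n-1)T/2})$, and the balls have bounded overlap. Hence $\delta(\Gamma_a)\le(n-1)/2$.

Theorem B now gives
$$\max\{\dim E_\psi,\tfrac{n-1}2\}=\max\{\delta_\infty,\tfrac{n-1}2\},$$
so $q(\dim E_\psi)=q(\delta_\infty)$.

Finally, suppose that $M$ has infinite volume and Cheeger constant $h(M)=0$. Buser's inequality $\lambda_0(M)\le c_nh(M)$ for non-compact $M$ [Bu] gives $\lambda_0(M)=0$. Zero is not an eigenvalue, because the volume is infinite. So $\lambda_{\rm ess}=0$, and $\dim E_\psi=n-1$. Since $E_\psi$ consists of non-conical limit points, Theorem C follows. ∎
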